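\documentclass[reqno,11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb,amsthm,mathtools}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Corollary}{Corollary}[section]
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cG}{\mathcal G}
\newcommand{\cV}{\mathcal V}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\WF}{\mathrm{WF}_A}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}
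\title[Ten Martini Problem for analytic potentials]{Ten Martini Problem for all analytic potentials, outside a countable set of couplings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every nonconstant analytic potential and every irrational frequency, we prove that the one-frequency Schr\"odinger operator has Cantor spectrum for all but countably many coupling constants. For a typical potential, no nonzero coupling is exceptional at any irrational frequency.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Motivations and Main Results}

We study the one-frequency Schr\"odinger operators on $\ell^2(\Z)$,
\begin{equation}\label{op}
(H_{v,\alpha,x}u)_n=u_{n+1}+u_{n-1}+v(x+n\alpha)u_n,
\end{equation}
where the potential $v$ is real analytic on $\T=\R/\Z$, the frequency $\alpha$ is irrational, and $x\in\T$. The spectrum $\Sigma_{v,\alpha}$ does not depend on $x$ and has no isolated points. It is therefore a Cantor set exactly when it contains no interval.

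For the almost Mathieu potential $2\lambda\cos2\pi x$, the absence of intervals is the Ten Martini Problem of Kac and Simon, solved by Avila and Jitomirskaya \cite{AJ}. Its dry version asks for every gap to be open. This was proved by Avila, You and Zhou \cite{AYZ} for $\lambda\ne\pm1$, and recently at the critical coupling as well (see Borgnia--Faust \cite{BF}). These theorems stand apart from most results on Cantor spectrum because no irrational frequency is left out.

One would like to know whether this is a property of the cosine or of analytic potentials in general. Ge, Jitomirskaya and You \cite{GJY2} have settled the question where the Lyapunov exponent is positive: there the spectrum never contains an interval. Where the exponent vanishes the corresponding statement is not to be expected, since Argentieri and Avila have announced small analytic potentials whose spectrum contains intervals (see \cite[Section 1]{GJY2}). The problem that remains is to show, for an arbitrary potential and an arbitrary frequency, that such intervals are accidents.

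We prove that they cannot survive a change of the coupling.

\begin{Theorem}\label{main}
Let $v$ be nonconstant and real analytic, and let $\alpha$ be irrational. Then $\Sigma_{\lambda v,\alpha}$ is a Cantor set for all $\lambda\in\R$ outside a countable set.
\end{Theorem}

There is no assumption on the size of $\lambda$, on the arithmetic of $\alpha$, or on the acceleration. The result is in fact more precise. Let $N_{v,\alpha}$ be the integrated density of states. It is constant on each spectral gap, and by gap labelling its value there belongs to $\Z+\alpha\Z$. Given an open interval $J\subset(0,1)$, we call $v$ \emph{gapless on $J$} if $N_{v,\alpha}^{-1}(J)\subset\Sigma_{v,\alpha}$, that is, if all gaps whose density of states would lie in $J$ are closed.

\begin{Theorem}\label{finite}
Let $v_0,v$ be real analytic with $v$ nonconstant, let $\alpha$ be irrational, and let $J\subset(0,1)$ be an open interval. Then $v_0+\lambda v$ is gapless on $J$ for at most finitely many $\lambda\in\R$.
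\end{Theorem}

Theorem \ref{main} follows by letting $J$ run over the intervals with rational endpoints.

\begin{Remark}
The Fourier coefficients of $\lambda v$ are the hopping amplitudes, in one lattice direction, of a two-dimensional electron in a magnetic field with flux $\alpha$. In this language Theorem \ref{finite} says that any window of filling factors contains a quantum Hall gap, for all but finitely many values of the anisotropy $\lambda$.
\end{Remark}

\begin{Remark}
The announced examples mean that the exceptional set in Theorem \ref{main} cannot be reduced to $\{0\}$ in general. We do not decide whether it is $\{0\}$ for every trigonometric polynomial. Nor do we claim that all gaps are open, which fails for general analytic potentials \cite{LWWZ}.
\end{Remark}

\subsection{Previous progress}

Beyond the almost Mathieu operator, the earlier results are of three kinds.

The first kind perturbs the potential within a function space. Eliasson \cite{E} obtained Cantor spectrum for generic small analytic potentials and Diophantine frequencies, and Avila, Bochi and Damanik \cite{ABD} for generic continuous potentials. In the perturbative Diophantine setting, Puig and Sim\'o \cite{PS} proved that the boundaries of a given gap depend analytically on parameters. This is the closest earlier form of the rigidity that we use. It relies on reducibility at the gap edges, which may fail for Liouvillean frequencies.

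The second kind assumes a positive Lyapunov exponent. Goldstein and Schlag \cite{GS} treated almost every frequency, Ge, Jitomirskaya and You \cite{GJY2} every irrational frequency, and Han, Schlag and Yang \cite{HSY} gave another proof for Diophantine frequencies.

The third kind concerns Type I operators, a class defined by a condition on the acceleration which includes the small perturbations of the almost Mathieu operator. They have Cantor spectrum for every irrational frequency \cite{GJY1}, and their noncritical gaps are open under the hypotheses of \cite{LXZ,Ge}. As in \cite{AYZ}, the proofs go through Aubry duality and use that the relevant dual dynamics is two-dimensional.

None of these applies to a prescribed potential outside the Type I class at energies with zero exponent. This is the case treated here.

\subsection{Novelty, ideas of the proof}

We do not try to open any particular gap, and we make no use of Aubry duality. Instead we prove a conservation law. By an \emph{analytic family} we mean a real analytic function $(t,x)\mapsto v_t(x)\in\R$ on $\cT\times\T$, where $\cT\subset\R$ is an open interval.

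\begin{Theorem}\label{rigid}
Let $(v_t)_{t\in\cT}$ be an analytic family, $\alpha$ irrational, and $J\subset(0,1)$ an open interval. If the set of $t$ for which $v_t$ is gapless on $J$ has an accumulation point in $\cT$, then $v_t$ is gapless on $J$ for every $t\in\cT$.
\end{Theorem}

Since there are gaps at large coupling, Theorem \ref{finite} is a consequence. Theorem \ref{rigid} is global in $t$, while the Lyapunov exponent is far from analytic, and the proof has three steps.

The first is a \emph{quantitative Kotani theory}. Avila and Jitomirskaya \cite{AJ} combined Kotani theory with Hartogs' theorem to see that the Weyl function is analytic in the phase over an interval of zero exponent. We show that the width of analyticity is at least the square root of the distance to the endpoints. Near a critical energy, Avila's global theory \cite{Aglobal} allows only a linear width. This gives a result of independent interest.

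\begin{Theorem}\label{endpoint}
Let $v$ be real analytic and $\alpha$ irrational. Every energy in a nondegenerate closed interval contained in $\Sigma_{v,\alpha}$, including its endpoints, is subcritical.
\end{Theorem}

The second step is an \emph{analytic continuation in the parameter}. If gapless parameters accumulate, then the Lyapunov exponent vanishes on an open subset of the $(E,t)$-plane. This is only a local statement. As $t$ moves, gaps could open at the ends of the gapless interval, one after another, until nothing is left.

The third step is a \emph{Holmgren argument} which forbids this erosion. The exponent is the boundary value of a pluriharmonic function on a wedge, so its zero set has a domain of dependence, as in Borchers' double cone theorem \cite{Bo}. If the interval erodes, the density of states at its endpoint passes through a typical value. By Theorem \ref{endpoint} and the Almost Reducibility Conjecture \cite{Aac,Akam}, the cocycle at that endpoint is conjugate to rotations. A monotonicity argument in the spirit of Avila--Krikorian \cite{AK} then shows that the wedge can be opened almost to a half-space. The speed of erosion must therefore be zero.

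\subsubsection{All couplings and all frequencies at once}

The exceptional set in Theorem \ref{main} depends on $\alpha$. For a typical potential one can remove all exceptions simultaneously, and obtain the exact analogue of the Ten Martini theorem. For $h>0$, let $\cV_h$ be the Banach space of real potentials with $\sum_k|\hat v(k)|e^{2\pi h|k|}<\infty$. We use as coordinates the coefficients in the basis $1,\cos2\pi kx,\sin2\pi kx$, $k\ge1$.

\begin{Theorem}\label{typical}
There is a set $\mathcal E\subset\cV_h$ such that for $v\notin\mathcal E$, the spectrum $\Sigma_{\lambda v,\alpha}$ is a Cantor set for every $\lambda\neq0$ and every irrational $\alpha$. The set $\mathcal E$ is meager, and it is null for every Borel probability measure on $\cV_h$ under which the coordinates are independent and have densities.
\end{Theorem}

This is proved in Section \ref{sec:typ} by a second variation argument.

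\section{Preliminaries}

Except in Section \ref{sec:typ}, the irrational $\alpha$ is fixed and omitted from the notation. Its continued fraction denominators are $q_j$. We write $\HH=\{\Im z>0\}$, and $\|\cdot\|_\T$ for the distance to $\Z$. Standard facts on ergodic operators quoted without reference can be found in \cite{DF}.

\subsection{Cocycle, Lyapunov exponent}

For $A\in C^0(\T,\SL(2,\C))$, put $A_n(x)=A(x+(n-1)\alpha)\cdots A(x)$, and let
$$L(A)=\lim_{n\to\infty}\frac1n\int_\T\ln\|A_n(x)\|\,dx\ge0 .$$
The cocycle $(\alpha,A)$ is uniformly hyperbolic if $\|A_n(x)\|$ grows exponentially, uniformly in $x$. Equivalently, no nonzero vector has a bounded two-sided orbit. The exponent is continuous on analytic cocycles \cite{BJ,JKS}. In a holomorphic family it is pluriharmonic on the open set of uniformly hyperbolic parameters \cite{Aglobal}.

\subsection{Schr\"odinger operator, Integrated density of states}\label{sec:schr}

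The equation $H_{v,\alpha,x}\psi=z\psi$ corresponds to the cocycle
$$A^{(z)}(x)=\begin{pmatrix}z-v(x)&-1\\1&0\end{pmatrix},\qquad
A^{(z)}_j(x)\binom{\psi_0}{\psi_{-1}}=\binom{\psi_j}{\psi_{j-1}} .$$
We denote its exponent by $L(z)$, and that of $A^{(z)}(\cdot+i\epsilon)$ by $L(z;\epsilon)$. The exponent is positive outside the spectrum. The function $N$ is continuous in the energy and the potential, the support of $dN$ is the spectrum, and
\begin{equation}\label{thouless}
L(z)=\int\ln|z-E'|\,dN(E').
\end{equation}
The fibered rotation number $\rho$ of $A^{(E)}$ satisfies $N(E)=1-2\rho$. A conjugacy $B:\T\to\PSL(2,\R)$ changes $2\rho$ by an element of $\Z+\alpha\Z$.

Suppose that $\Im(z-v(x))>0$ for all $x$, where $v$ may be complex valued. Then $m\mapsto z-v(x)-1/m$ maps $\HH$ into itself, and the cocycle is uniformly hyperbolic. Its unstable direction is spanned by $(m(x,z),1)$ with $m(x,z)\in\HH$, and $m$ depends holomorphically on holomorphic parameters. The function
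\begin{equation}\label{Phi}
\Phi=\pi+i\int_\T\ln m(x,z)\,dx
\end{equation}
satisfies $\Im\Phi=L$ and $0<\Re\Phi<\pi$. For real $v$, its boundary value is $\pi N(E)+iL(E)$.

\begin{Theorem}[Kotani \cite{K}, Simon \cite{S}]\label{kotani}
Let $L=0$ on an open interval $I$, and put $\Omega=\C\setminus(\R\setminus I)$. For almost every $x$, the function $m(x,\cdot)$ extends to a holomorphic map $\Omega\to\HH$. For $\Im z<0$ the extension gives the stable direction of $A^{(z)}$.
\end{Theorem}

\subsection{Global theory and almost reducibility}

A real energy $E$ is \emph{subcritical} if $L(E;\epsilon)=0$ for all small $|\epsilon|$.

\begin{Theorem}[Avila \cite{Aglobal}]\label{global}
The function $\epsilon\mapsto L(z;\epsilon)$ is convex and piecewise affine, with slopes in $2\pi\Z$, and it is even for real $z$. If it is affine and positive near $\epsilon_0$, then $A^{(z)}(\cdot+i\epsilon_0)$ is uniformly hyperbolic. In that case the slope at $\epsilon_0$ is locally constant in $z$.
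\end{Theorem}

Let $R_\phi$ be the rotation by the angle $2\pi\phi$.

\begin{Theorem}\label{rotations}
Let $E$ be subcritical, and suppose that for some $\gamma>0$,
\begin{equation}\label{dioph}
\|N(E)-k\alpha\|_\T\ge\gamma(1+|k|)^{-2},\qquad k\in\Z .
\end{equation}
Then there exist $B\in C^\omega(\T,\PSL(2,\R))$ and $\varphi\in C^\omega(\T,\R)$ such that
$$B(x+\alpha)^{-1}A^{(E)}(x)B(x)=R_{\varphi(x)} .$$
\end{Theorem}

This holds for every irrational $\alpha$. The Almost Reducibility Conjecture, proved by Avila \cite{Aac,Akam}, conjugates a subcritical cocycle arbitrarily close to a constant, and a conjugacy preserves \eqref{dioph} up to the value of $\gamma$. Close to a constant, the statement is the rotations reducibility theorem of Hou--You \cite{HY}, in its form for cocycles \cite{YZ}; see also Avila--Fayad--Krikorian \cite{AFK}.

\begin{Theorem}[Ge--Jitomirskaya--You \cite{GJY2}]\label{super}
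For a real analytic $v$ and irrational $\alpha$, the set $\{E\in\Sigma_{v,\alpha}:L(E)>0\}$ contains no interval.
\end{Theorem}

As $L$ is continuous, it follows that
\begin{equation}\label{equiv}
v\text{ is gapless on }J\quad\Longleftrightarrow\quad L=0\text{ on }N^{-1}(J).
\end{equation}

\subsection{Holmgren's theorem}

We need the following form of the domain of dependence property.

\begin{Lemma}\label{holmgren}
Let $\mathcal B\subset\C^2$ be a ball centered at $0$, with coordinates $(\zeta,s)$, and let $\epsilon>0$. Let $u$ be bounded and continuous on $\mathcal B$, and pluriharmonic on the wedge $\{\Im\zeta>\epsilon|\Im s|\}\cap\mathcal B$. Suppose that the real diamond
$$\Delta=\{(\zeta,s)\in\R^2:|\zeta-a|+\epsilon|s|<d\}$$
lies in $\mathcal B$, and that $u|_{\R^2}$ vanishes in a neighborhood of $\Delta\cap\{s=0\}$. Then $u=0$ on $\Delta$.
\end{Lemma}

\begin{proof}
The wedge is convex, so $u=\Im f$ there for a holomorphic $f$. Since $u$ is bounded, $f$ grows at most logarithmically towards $\R^2$ in any smaller cone. By \cite[Theorem 8.4.8]{Ho}, applied to the boundary value of $f$ and to its conjugate, the analytic wave front set of $u_0=u|_{\R^2}$ satisfies
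\begin{equation}\label{wf}
\WF(u_0)\subset\{|\xi_s|\le\epsilon|\xi_\zeta|\}.
\end{equation}

Let $g\in C_c^\infty(a-d,a+d)$ satisfy $g\ge0$ and $\epsilon|g'|<1$. For $\theta\in[0,1]$, consider the compact set $\{\zeta\in\supp g,\ 0\le s\le\theta g(\zeta)\}\subset\Delta$. Suppose that one of these sets meets $\supp u_0$, and take the least such $\theta$. At a point of contact we have $s=\theta g(\zeta)>0$, and near it $\supp u_0$ lies in $\{s\ge\theta g(\zeta)\}$. By \cite[Theorem 8.5.6]{Ho}, the conormal $(-\theta g',1)$ belongs to $\WF(u_0)$. This contradicts \eqref{wf}.

Every point of $\Delta$ with $s>0$ lies under the graph of such a function $g$. The case $s<0$ is symmetric.
\end{proof}

\section{Quantitative Kotani Theory}

In this section the potential is fixed.

\begin{Proposition}\label{sqrt}
Let $L=0$ on an open interval $I$, and let $\Omega$ be as in Theorem \ref{kotani}. Then $m$ extends to a continuous map $\T\times\Omega\to\HH$, holomorphic in $z$. Moreover, there is $c>0$ such that
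\begin{equation}\label{width}
L(E;\epsilon)=0\qquad\text{for }E\in I,\quad|\epsilon|<c\sqrt{\dist(E,\partial I)} .
\end{equation}
\end{Proposition}

\begin{proof}
Put $\mu=(m-i)/(m+i)$, and let $\mu_k(z)$ be its Fourier coefficients in $x$. By Theorem \ref{kotani}, they are holomorphic in $\Omega$ and bounded by $1$.

Choose $h_0>0$ such that $v$ is holomorphic near $\{|\Im x|\le h_0\}$. Choose a closed disc $D\subset\HH$ so far from the real axis that $\Im(z-v(x))\ge1$ for $z\in D$ and $|\Im x|\le h_0$. For $z\in D$, the function $\mu(\cdot,z)$ is then holomorphic and bounded by $1$ on this strip, so $|\mu_k(z)|\le e^{-2\pi h_0|k|}$.

Let $\omega(z)$ be the harmonic measure of $\partial D$ in $\Omega\setminus D$, with $\omega=1$ on $D$. The two constants theorem gives
\begin{equation}\label{twoconst}
|\mu_k(z)|\le e^{-2\pi h_0|k|\omega(z)},\qquad z\in\Omega .
\end{equation}
Hence the Fourier series converges locally uniformly on $\T\times\Omega$ to a continuous function with $|\mu|\le1$. For each $x$ we have $|\mu|<1$ on $D$, and thus on $\Omega$ by the maximum principle. This proves the first claim.

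Write $I=(a-b,a+b)$. The map $\xi\mapsto a+b\sin\xi$ takes the strip $|\Re\xi|<\pi/2$ conformally onto $\Omega$. Hopf's lemma at $\xi=\pm\pi/2$ shows that
\begin{equation}\label{hm}
\omega(E)\ge c'\sqrt{\dist(E,\partial I)},\qquad E\in I .
\end{equation}

Fix $E\in I$. By \eqref{twoconst}, the vector
$$U(x)=\big(i(1+\mu(x,E)),\,1-\mu(x,E)\big)$$
is holomorphic in $|\Im x|<h_0\omega(E)$, and it never vanishes. For real $x$ it is proportional to $(m,1)$. The invariance of this direction extends analytically from $z\in\HH$ to $z=E$, and then from real $x$ to the strip. Thus
$$A^{(E)}(x)U(x)=\kappa(x)U(x+\alpha)$$
for a nonvanishing holomorphic function $\kappa$. Comparing second components,
$$\kappa(x)=\frac{i(1+\mu(x,E))}{1-\mu(x+\alpha,E)} .$$
Since $|\mu|<1$ on $\T$, the winding number of $\kappa$ is zero. Therefore $\int\ln|\kappa(x+i\epsilon)|\,dx$ does not depend on $\epsilon$. As the cocycle has an invariant line, the absolute value of this integral is $L(E;\epsilon)$. So $L(E;\epsilon)=L(E)=0$ for $|\epsilon|<h_0\omega(E)$, and \eqref{hm} gives \eqref{width}.
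\end{proof}

\noindent\textbf{Proof of Theorem \ref{endpoint}:}
Let $I$ be the interior of the given interval. By Theorem \ref{super} and continuity, $L=0$ on $\overline I$. The points of $I$ are subcritical by \eqref{width}.

Suppose that an endpoint $E_*$ is not subcritical. By Theorem \ref{global}, there are an integer $p\ge1$ and $\epsilon_0>0$ such that $L(E_*;\epsilon)=2\pi p\,\epsilon$ on $[0,2\epsilon_0]$. The cocycle at height $\epsilon_0$ is then uniformly hyperbolic. For $z$ near $E_*$, the function $L(z;\epsilon_0)$ is therefore harmonic, and the slope at $\epsilon_0$ is still $2\pi p$. By convexity,
$$L(E;\epsilon)\ \ge\ L(E;\epsilon_0)+2\pi p(\epsilon-\epsilon_0)\ \ge\ 2\pi p\,\epsilon-C|E-E_*| .$$
Take $E\in I$ close to $E_*$ and $\epsilon=\frac c2\sqrt{|E-E_*|}$. The left side vanishes by \eqref{width}, while the right side is positive. This is a contradiction. \qed

\section{Analytic Continuation in the Parameter}

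In this section and the next, $(v_t)_{t\in\cT}$ is an analytic family, extended holomorphically to complex $t$ near $\cT$. We write $L(z,t)$, $N(E,t)$ and $\Phi(z,t)$ for the corresponding functions.

Locally $|\Im v_t(x)|\le M|\Im t|$ for real $x$. By Section \ref{sec:schr}, $\Phi$ is thus holomorphic and locally bounded, up to the real edge, on the wedge
\begin{equation}\label{wedge}
\Im z>M|\Im t| .
\end{equation}
Define
$$\cZ=\text{the interior of }\{(E,t)\in\R\times\cT:L(E,t)=0\}.$$

\begin{Proposition}\label{accum}
Let $t_j\to t_0\in\cT$ with $t_j\ne t_0$, and let $I$ be an open interval. Suppose that $L(\cdot,t_j)$ vanishes on each compact subinterval of $I$ for all large $j$. Then $I\times\{t_0\}\subset\cZ$, and $\Phi$ extends holomorphically to a complex neighborhood of $I\times\{t_0\}$.
\end{Proposition}

\begin{proof}
For real $t$ near $t_0$ and small $y=\Im z>0$, Cauchy's estimates in the wedge \eqref{wedge} give
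\begin{equation}\label{cauchy}
\frac1{n!}|\partial_t^n\Phi(z,t)|\le C(M/y)^n .
\end{equation}
These derivatives therefore have distributional boundary values as $y\to0$, attained uniformly in $t$ \cite[Theorem 3.1.11]{Ho}. Hence, for real $\chi\in C_c^\infty(I)$, the function
$$F(t)=\int\chi(E)L(E,t)\,dE=\lim_{y\to0^+}\Im\int\chi(E)\Phi(E+iy,t)\,dE$$
is $C^\infty$ and can be differentiated under the limit. It vanishes at $t_j$ for large $j$, so all its derivatives vanish at $t_0$.

Put $\Phi_n(z)=\partial_t^n\Phi(z,t_0)/n!$. We have shown that $\Im\Phi_n(\cdot+i0)=0$ on $I$ as a distribution. By the reflection principle, $\Phi_n$ extends holomorphically across $I$, is real on $I$, and satisfies $|\Phi_n(z)|\le C(M/|\Im z|)^n$.

Let $D$ be a small disc whose diameter is an interval $[a,b]\subset I$. On $\partial D$ we have $|(z-a)(z-b)|=(b-a)|\Im z|$. The maximum principle gives
$$|(z-a)(z-b)|^n\,|\Phi_n(z)|\le C\big(M(b-a)\big)^n,\qquad z\in D .$$
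So $\sum_n\Phi_n(z)(t-t_0)^n$ converges near each point of $(a,b)\times\{t_0\}$. The sum extends $\Phi$ and is real at real points. By continuity of $L$, we have $L=\Im\Phi=0$ at these points.
\end{proof}

The proposition applies in particular at any point of $\cZ$. Thus $N=\Phi/\pi$ is real analytic on $\cZ$. Since $\Im\Phi>0$ for $\Im z>0$ and real $t$, Hopf's lemma gives $\partial_EN>0$ on $\cZ$. It follows that
$$\cG=\{(N(E,t),t):(E,t)\in\cZ\}$$
is open. If $(n,t)\in\cG$, then there is only one energy with $N(E,t)=n$, because $N(\cdot,t)$ is monotone. By \eqref{equiv},
\begin{equation}\label{Ggapless}
J\times\{t\}\subset\cG\quad\Longrightarrow\quad v_t\text{ is gapless on }J .
\end{equation}

\begin{Corollary}\label{limit}
If $v_{t_j}$ is gapless on $J$, where $t_j\to t_0\in\cT$ and $t_j\ne t_0$, then $J\times\{t_0\}\subset\cG$.
\end{Corollary}

\begin{proof}
Let $I=\{E:N(E,t_0)\in J\}$. By continuity of $N$, each compact subinterval of $I$ is mapped into $J$ by $N(\cdot,t_j)$ for large $j$. Now use \eqref{equiv} and Proposition \ref{accum}.
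\end{proof}

\section{Holmgren Argument}

We now show that $\cG$ cannot become narrower as $t$ varies. Call $n\in(0,1)$ \emph{good} if it satisfies the Diophantine condition \eqref{dioph} for some $\gamma>0$, and if $\|q_jn\|_\T$ does not tend to $0$ as $j\to\infty$. Almost every $n$ is good. For the first condition this is the Borel--Cantelli lemma, and for the second it follows from the Riemann--Lebesgue lemma.

\subsection{Opening the wedge}

\begin{Lemma}\label{open}
Suppose that $E_*$ is subcritical for $v_{t_*}$, and that $n_*=N(E_*,t_*)$ is good. Then there are $C_0>0$ and $\sigma\in\R$ with the following properties.
\begin{enumerate}
\item $|N(E,t_*)-n_*|\le C_0|E-E_*|$ for all $E$.
\item Put $s=t-t_*$ and $\zeta=z-E_*-\sigma s$. For every $\epsilon>0$, there is a ball in $\C^2$ centered at $(\zeta,s)=0$ in which the cocycle is uniformly hyperbolic whenever $\Im\zeta>\epsilon|\Im s|$.
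\end{enumerate}
\end{Lemma}

\begin{proof}
Let $B$ and $\varphi$ be given by Theorem \ref{rotations}. The same $B$ conjugates $A^{(E_*+iy)}$ to within $O(y)$ of rotations, so $L(E_*+iy,t_*)\le Cy$. On the other hand, \eqref{thouless} and $L(E_*,t_*)=0$ give
$$L(E_*+iy,t_*)=\frac12\int\ln\Big(1+\frac{y^2}{(E'-E_*)^2}\Big)dN(E')\ge\frac{\ln2}2\big(N(E_*+y,t_*)-N(E_*-y,t_*)\big).$$
This proves (1).

For (2), let $f=B_{11}-iB_{12}$. It never vanishes, and $f^2$ is a continuous function on $\T$. With $\varphi_j(x)=\sum_{l<j}\varphi(x+l\alpha)$, the real solutions of the eigenvalue equation at $(E_*,t_*)$ are
$$\psi_j=\Re\big(c\,e^{2\pi i\varphi_j(x)}f(x+j\alpha)\big),\qquad c\in\C .$$
We claim that for every continuous $g$, uniformly in $x$ and $c$,
\begin{equation}\label{avg}
\frac1\ell\sum_{j=0}^{\ell-1}g(x+j\alpha)\psi_j^2=\frac{|c|^2}2\Big(\int_\T g|f|^2dx+o(1)\Big),\qquad\ell\to\infty .
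\end{equation}
Expanding the square and using unique ergodicity, it suffices to show that
$$S_\ell(x)=\frac1\ell\sum_{j=0}^{\ell-1}e^{4\pi i\varphi_j(x)}(gf^2)(x+j\alpha)$$
tends to $0$ uniformly. Let $\bar\varphi=\int\varphi$, and let $q$ run over the denominators of $\alpha$. By the Denjoy--Koksma inequality in Herman's form \cite{He}, $\varphi_q-q\bar\varphi\to0$ uniformly. Replacing $j$ by $j+q$ in the sum gives
$$|1-e^{4\pi iq\bar\varphi}|\,|S_\ell(x)|\le\eta_q+Cq/\ell,\qquad\text{where }\eta_q\to0\text{ as }q\to\infty.$$
Now $2\bar\varphi\in-n_*+\Z+\alpha\Z$ and $\|q\alpha\|_\T\to0$. Since $n_*$ is good, the first factor is bounded below along a sequence of denominators. Letting $\ell\to\infty$ and then $q\to\infty$ proves \eqref{avg}.

Let $\dot v=\partial_tv_t|_{t=t_*}$, and choose
$$\sigma=\frac{\int\dot v|f|^2dx}{\int|f|^2dx}.$$
By \eqref{avg} with $g=\dot v-\sigma$ and with $g=1$, there is $\ell\ge2$ such that, for all $x$ and all real solutions,
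\begin{equation}\label{block}
\Big|\sum_{j=0}^{\ell-1}\big(\dot v(x+j\alpha)-\sigma\big)|\psi_j|^2\Big|\le\frac\epsilon4\sum_{j=0}^{\ell-1}|\psi_j|^2 .
\end{equation}
Taking real and imaginary parts, \eqref{block} holds for complex solutions too. The two sums are Hermitian forms in $(\psi_0,\psi_1)$ depending continuously on $(x,z,t)$, and the second is positive definite. So \eqref{block} holds, with $\epsilon/2$ in place of $\epsilon/4$, for the solutions at all complex $(z,t)$ near $(E_*,t_*)$.

For real $x$ we have $\Im v_t(x)=\Im s\cdot(\dot v(x)+O(|s|))$. Hence, in a smaller ball, all solutions satisfy
\begin{equation}\label{positive}
\sum_{j=0}^{\ell-1}\Im\big(z-v_t(x+j\alpha)\big)|\psi_j|^2\ \ge\ \big(\Im\zeta-\epsilon|\Im s|\big)\sum_{j=0}^{\ell-1}|\psi_j|^2 .
\end{equation}
As $x$ is arbitrary, this holds on every block of $\ell$ consecutive sites.

Assume that $\Im\zeta>\epsilon|\Im s|$, and let $\psi$ be a bounded solution. The flux $W_j=\Im(\psi_j\overline{\psi_{j-1}})$ satisfies
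$$W_{j+1}-W_j=\Im\big(z-v_t(x+j\alpha)\big)|\psi_j|^2 .$$
Since $W$ is bounded, summing \eqref{positive} over blocks shows that $\psi\in\ell^2(\Z)$. Then $W_j\to0$ as $j\to\pm\infty$, and the same sum gives $\psi=0$. So the cocycle is uniformly hyperbolic.
\end{proof}

It matters that (2) holds in a full neighborhood of $(E_*,t_*)$, and down to the real edge. Nearby energies may be resonant, and we know nothing about their reducibility.

\subsection{The speed of erosion}

\begin{Proposition}\label{speed}
Let $n_*$ be good, and suppose that $(n_1,n_*)\times\{t_*\}\subset\cG$ for some $n_1<n_*$. Then for every $K>0$ and all sufficiently small $\delta>0$,
$$\{n_*-\delta\}\times[t_*-K\delta,\,t_*+K\delta]\subset\cG .$$
The same holds with $n_*+\delta$, if the given interval lies to the right of $n_*$.
\end{Proposition}

\begin{proof}
We treat the first case; the second is symmetric. The energies with $n_1<N(E,t_*)<n_*$ form an open interval $I$ with $I\times\{t_*\}\subset\cZ$. Its right endpoint $E_*$ satisfies $N(E_*,t_*)=n_*$, and it is subcritical by Theorem \ref{endpoint}.

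Apply Lemma \ref{open} with $\epsilon<1/(2C_0K)$. Let $\mathcal B$ be the resulting ball, and work in the coordinates $(\zeta,s)$. The exponent $L$ is continuous on $\mathcal B$ and pluriharmonic on the wedge $\Im\zeta>\epsilon|\Im s|$.

We first bound the slope of the level curves of $N$. Near a point of $\cZ\cap\mathcal B$, the function $\Phi$ is holomorphic. The identity $\Im\Phi=L$ holds on \eqref{wedge}, and it extends by analyticity to the wedge $\Im\zeta>\epsilon|\Im s|$. Since $L\ge0$, the differential $dN$ is nonnegative on the cone $\{\zeta>\epsilon|s|\}$. That is,
\begin{equation}\label{slope}
|\partial_sN|\le\epsilon\,\partial_\zeta N\qquad\text{on }\cZ\cap\mathcal B .
\end{equation}

For small $\delta$, let $(-d,0)$ be the point of $I\times\{t_*\}$ where $N=n_*-\delta$. Then $d\to0$ as $\delta\to0$, and $d\ge\delta/C_0$ by Lemma \ref{open}(1). For small $\delta$, the diamond
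$$\Delta=\{|\zeta+d|+\epsilon|s|<d\}$$
lies in $\mathcal B$, and $\Delta\cap\{s=0\}\subset\cZ$. By Lemma \ref{holmgren}, $\Delta\subset\cZ$.

By \eqref{slope}, the level curve $N=n_*-\delta$ through $(-d,0)$ satisfies $|\zeta+d|\le\epsilon|s|$ as long as it stays in $\Delta$. It therefore remains in $\Delta$ for $|s|<d/(2\epsilon)$. Finally, $d/(2\epsilon)\ge\delta/(2C_0\epsilon)>K\delta$.
\end{proof}

\subsection{Proofs of the main theorems}\

\smallskip
\noindent\textbf{Proof of Theorem \ref{rigid}:}
Let $t_0$ be an accumulation point. By Corollary \ref{limit}, $J\times\{t_0\}\subset\cG$. We show that $J\times\{t\}\subset\cG$ for all $t>t_0$. The case $t<t_0$ is the same, and the theorem then follows from \eqref{Ggapless}.

Let $b=\sup\cT$, and define the exit time
$$\tau(n)=\sup\{t\in\cT:\ t\ge t_0,\ \{n\}\times[t_0,t]\subset\cG\}\in(t_0,b],\qquad n\in J .$$
Since $\cG$ is open, $\tau$ is lower semicontinuous, and $(n,\tau(n))\notin\cG$ whenever $\tau(n)<b$. We must prove that $\tau\equiv b$.

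\emph{Step 1: $\tau$ has no local minimum with value less than $b$.} Suppose that $\tau\ge\tau(n)$ on an open interval $J'\ni n$, with $\tau(n)<b$. By \eqref{Ggapless}, $v_t$ is gapless on $J'$ for $t_0\le t<\tau(n)$. Corollary \ref{limit} gives $J'\times\{\tau(n)\}\subset\cG$, a contradiction.

\emph{Step 2: if $\tau\not\equiv b$, then $\tau$ is strictly monotone and less than $b$ on some interval.} Let $\tau(n_0)<b$. By Step 1, there is $n_1\in J$ with $\tau(n_1)<\tau(n_0)$. Assume that $n_1>n_0$; the other case is symmetric. Let $n_1\le n<n'$ in $J$. The minimum of $\tau$ on $[n_0,n']$ is attained, and it is at most $\tau(n_1)$. So it is not attained at $n_0$, and by Step 1 it is not attained in the interior. Hence $\tau(n')<\tau(n)$. Thus $\tau$ is strictly decreasing on $[n_1,\sup J)$.

\emph{Step 3.} A monotone function has a finite derivative almost everywhere. So there is a good $n_*\in(n_1,\sup J)$ at which $\tau'(n_*)$ exists and is finite. Put $t_*=\tau(n_*)$. For $n\in(n_1,n_*)$ we have $\tau(n)>t_*$, and so $(n_1,n_*)\times[t_0,t_*]\subset\cG$. By Proposition \ref{speed}, for every $K$ and all small $\delta$,
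$$\tau(n_*-\delta)\ge\tau(n_*)+K\delta .$$
This contradicts the finiteness of $\tau'(n_*)$. \qed

\smallskip
\noindent\textbf{Proof of Theorems \ref{finite} and \ref{main}:}
For large $|\lambda|$, the exponent of $v_0+\lambda v$ is positive on the whole spectrum. This is the argument of Sorets and Spencer \cite{SS}, which we recall. Let $v_0$ and $v$ be holomorphic near $\{|\Im x|\le h\}$. For $|\lambda|\ge1$ and $E$ in the spectrum, the ratio $E/\lambda$ stays in a fixed compact set. As $v$ is nonconstant, compactness gives $\delta>0$ with the following property: for each $c$ in that set there is $\epsilon\in[h/4,h/2]$ such that $|v-c|\ge\delta$ on the line $\Im x=\epsilon$. For $c=E/\lambda$ and large $|\lambda|$, it follows that $L(E;\epsilon)\ge\ln|\lambda|-C$. Also $L(E;h)\le\ln|\lambda|+C$. By convexity, $L(E;0)\ge\ln|\lambda|-3C>0$.

By \eqref{equiv}, the set of $\lambda$ for which $v_0+\lambda v$ is gapless on $J$ is therefore bounded. By Theorem \ref{rigid} it has no accumulation point, so it is finite. This proves Theorem \ref{finite}.

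If $\Sigma_{\lambda v,\alpha}$ contains an interval, then $N$ is strictly increasing on it, and $\lambda v$ is gapless on some $J$ with rational endpoints. This proves Theorem \ref{main}. \qed

\section{Typical Potentials}\label{sec:typ}

We now let the frequency vary. Write $G_x(z)=(H_{v,\alpha,x}-z)^{-1}$. For a family of operators $X_x$, put $\operatorname{tr}X=\int_\T X_x(0,0)\,dx$. A potential $w$ acts as multiplication by $w(x+n\alpha)$.

Fix $\chi\in C_c^\infty(\R)$ with $\chi\ge0$ and $\chi\not\equiv0$, and let $\tilde\chi=\chi*\ln|\cdot|$, a smooth function. For $\alpha\in\R$ and $v\in\cV_h$, set
$$F(\alpha,v)=\operatorname{tr}\tilde\chi(H_{v,\alpha,x}).$$
For irrational $\alpha$, \eqref{thouless} gives $F=\int\chi L\,dE\ge0$.

The function $F$ is $C^\infty$ in $v$, and each of its $v$-derivatives is locally Lipschitz in $(\alpha,v)$. Indeed, by the Helffer--Sj\"ostrand formula these derivatives are sums of integrals of $\operatorname{tr}(Gw_1G\cdots w_jG)$ against a compactly supported density that vanishes to infinite order on $\R$. Near the real axis we have the Combes--Thomas estimate
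\begin{equation}\label{CT}
|G_x(z)(n,n')|\le C|y|^{-1}e^{-c|y||n-n'|},\qquad y=\Im z .
\end{equation}
Replacing $\alpha$ by $\alpha'$ changes $v(x+n\alpha)$ and $w_i(x+n\alpha)$ by $O(|n||\alpha-\alpha'|)$. By \eqref{CT} and the resolvent identity, the traces are thus Lipschitz in $\alpha$, with constants polynomial in $1/|y|$.

\begin{Lemma}\label{rank}
Let $\alpha$ be irrational, and suppose that $L=0$ on an open interval containing $\supp\chi$. Then $d_vF(\alpha,v)=0$, and the Hessian $Q=d_v^2F(\alpha,v)$ is nonnegative and has infinite rank.
\end{Lemma}

\begin{proof}
The function $F(\alpha,\cdot)$ attains its minimum $0$ at $v$, so only the rank needs proof. Differentiating \eqref{thouless} twice,
$$Q(w,w')=-\lim_{y\to0^+}\int\chi(E)\,\Re\operatorname{tr}(GwGw')(E+iy)\,dE .$$
Let $c_k=\cos2\pi kx$ and $s_k=\sin2\pi kx$. Since $G_x$ is a symmetric matrix,
\begin{equation}\label{Qk}
Q(c_k,c_k)+Q(s_k,s_k)=\sum_{n\in\Z}b_n\cos2\pi kn\alpha,
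\end{equation}
where
$$b_n=-\lim_{y\to0^+}\int\chi(E)\,\Re\int_\T G_x(E+iy)(0,n)^2\,dx\,dE .$$
By \eqref{CT}, the integrand is $O(|y|^{-4}\langle n\rangle^{-2})$. The bound for boundary values in \cite[Theorem 3.1.11]{Ho} then gives $b_n=O(\langle n\rangle^{-2})$, which justifies \eqref{Qk}.

As $\alpha$ is irrational, the Ces\`aro mean in $k$ of the right side of \eqref{Qk} is $b_0$. By Theorem \ref{kotani} and Proposition \ref{sqrt}, the diagonal Green function extends continuously to $\T\times\supp\chi$, with
$$G_x(E+i0)(0,0)=\frac{i}{2\Im m(x+\alpha,E)} .$$
This is purely imaginary and nonzero, so $b_0>0$. Hence the left side of \eqref{Qk} does not tend to $0$.

On the other hand, for fixed $w'$ the functional $Q(\cdot,w')$ is integration against a continuous function. So $Q(c_k,w')$ and $Q(s_k,w')$ tend to $0$. If $Q$ had finite rank, we could write $Q(w,w)=\sum_{i,j}a_{ij}Q(w,w_i)Q(w,w_j)$ with finitely many fixed $w_i$. The left side of \eqref{Qk} would then tend to $0$.
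\end{proof}

\noindent\textbf{Proof of Theorem \ref{typical}:}
Choose a countable family of functions $\chi$ as above, such that every open interval contains the support of one of them. Let $Z_\chi$ be the set of triples $(\alpha,\lambda,v)$, with $\alpha$ irrational and $\lambda\ne0$, for which the exponent of $\lambda v$ vanishes on an open interval containing $\supp\chi$. By Theorem \ref{super}, if $\Sigma_{\lambda v,\alpha}$ contains an interval, then $(\alpha,\lambda,v)$ belongs to some $Z_\chi$. We take for $\mathcal E$ the union of the projections of the sets $Z_\chi$ to $\cV_h$.

Fix a point of $Z_\chi$. By Lemma \ref{rank}, there are three elements $w_1,w_2,w_3$ of the trigonometric basis such that the matrix $(Q(w_i,w_j))$ at $(\alpha,\lambda v)$ is invertible. Write $v=v'+\sum_ir_iw_i$, where $v'$ has zero coordinates along the $w_i$. The three equations
$$(d_vF)(\alpha,\lambda v)\,w_i=0,\qquad i=1,2,3,$$
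hold on $Z_\chi$. At the chosen point their Jacobian in $r\in\R^3$ is $\lambda(Q(w_i,w_j))$. By the implicit function theorem with Lipschitz parameters, near this point $Z_\chi$ lies in a graph $r=\phi(\alpha,\lambda,v')$ with $\phi$ Lipschitz.

Restrict $(\alpha,\lambda)$ to a small compact disc and $v'$ to a small closed ball. The projection of this graph to $\cV_h$ is closed. It meets each slice $v'+\operatorname{span}(w_1,w_2,w_3)$ in a Lipschitz image of a planar disc, which has zero three-dimensional Lebesgue measure. So the projection is nowhere dense, and by Fubini's theorem it is null for the measures in the statement. Since $\cV_h$ is separable, countably many such graphs cover each $Z_\chi$. \qed

\begin{thebibliography}{99}

\bibitem{Aac} A. Avila, Almost reducibility and absolute continuity I, arXiv:1006.0704.

\bibitem{Aglobal} A. Avila, Global theory of one-frequency Schr\"odinger operators, Acta Math. 215 (2015), 1--54.

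\bibitem{Akam} A. Avila, KAM, Lyapunov exponents, and the Spectral Dichotomy for typical one-frequency Schr\"odinger operators, arXiv:2308.11071.

\bibitem{ABD} A. Avila, J. Bochi, D. Damanik, Cantor spectrum for Schr\"odinger operators with potentials arising from generalized skew-shifts, Duke Math. J. 146 (2009), 253--280.

\bibitem{AFK} A. Avila, B. Fayad, R. Krikorian, A KAM scheme for $\SL(2,\R)$ cocycles with Liouvillean frequencies, Geom. Funct. Anal. 21 (2011), 1001--1019.

\bibitem{AJ} A. Avila, S. Jitomirskaya, The Ten Martini Problem, Ann. of Math. 170 (2009), 303--342.

\bibitem{AK} A. Avila, R. Krikorian, Monotonic cocycles, Invent. Math. 202 (2015), 271--331.

\bibitem{AYZ} A. Avila, J. You, Q. Zhou, Dry Ten Martini Problem in the non-critical case, arXiv:2306.16254.

\bibitem{Bo} H.-J. Borchers, \"Uber die Vollst\"andigkeit lorentzinvarianter Felder in einer zeitartigen R\"ohre, Nuovo Cimento 19 (1961), 787--793.

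\bibitem{BF} D. S. Borgnia, M. Faust, The Dry Ten Martini Problem at Criticality, arXiv:2112.06869v3 (2026).

\bibitem{BJ} J. Bourgain, S. Jitomirskaya, Continuity of the Lyapunov exponent for quasiperiodic operators with analytic potential, J. Stat. Phys. 108 (2002), 1203--1218.

\bibitem{DF} D. Damanik, J. Fillman, One-Dimensional Ergodic Schr\"odinger Operators I. General Theory, Grad. Stud. Math. 221, Amer. Math. Soc., 2022.

\bibitem{E} L. H. Eliasson, Floquet solutions for the 1-dimensional quasi-periodic Schr\"odinger equation, Comm. Math. Phys. 146 (1992), 447--482.

\bibitem{Ge} L. Ge, The Dry Ten Martini Problem for subcritical Type I operators, arXiv:2609.37438.

\bibitem{GJY1} L. Ge, S. Jitomirskaya, J. You, The Robust Ten Martini Problem, arXiv:2609.15812.

\bibitem{GJY2} L. Ge, S. Jitomirskaya, J. You, The Supercritical Ten Martini Problem, arXiv:2611.13068.

\bibitem{GS} M. Goldstein, W. Schlag, On resonances and the formation of gaps in the spectrum of quasi-periodic Schr\"odinger equations, Ann. of Math. 173 (2011), 337--475.

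\bibitem{HSY} R. Han, W. Schlag, F. Yang, Cantor spectrum at a fixed Diophantine frequency, arXiv:2611.31904.

\bibitem{He} M. Herman, Sur la conjugaison diff\'erentiable des diff\'eomorphismes du cercle \`a des rotations, Publ. Math. IH\'ES 49 (1979), 5--233.

\bibitem{Ho} L. H\"ormander, The Analysis of Linear Partial Differential Operators I, 2nd ed., Springer, 1990.

\bibitem{HY} X. Hou, J. You, Almost reducibility and non-perturbative reducibility of quasi-periodic linear systems, Invent. Math. 190 (2012), 209--260.

\bibitem{JKS} S. Jitomirskaya, D. Koslover, M. Schulteis, Continuity of the Lyapunov exponent for analytic quasiperiodic cocycles, Ergodic Theory Dynam. Systems 29 (2009), 1881--1905.

\bibitem{K} S. Kotani, Ljapunov indices determine absolutely continuous spectra of stationary random one-dimensional Schr\"odinger operators, in: Stochastic Analysis (Katata/Kyoto, 1982), North-Holland, 1984, 225--247.

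\bibitem{LWWZ} X. Li, D. Wang, Z. Wang, Q. Zhou, Acceleration and gap collapse: effective dispersion in quasiperiodic Schr\"odinger operators, arXiv:2611.35528.

\bibitem{LXZ} X. Li, D. Xu, Q. Zhou, Monotonicity, global symplectification and the stability of Dry Ten Martini Problem, arXiv:2601.02222.

\bibitem{PS} J. Puig, C. Sim\'o, Analytic families of reducible linear quasi-periodic differential equations, Ergodic Theory Dynam. Systems 26 (2006), 481--524.

\bibitem{S} B. Simon, Kotani theory for one dimensional stochastic Jacobi matrices, Comm. Math. Phys. 89 (1983), 227--234.

\bibitem{SS} E. Sorets, T. Spencer, Positive Lyapunov exponents for Schr\"odinger operators with quasi-periodic potentials, Comm. Math. Phys. 142 (1991), 543--566.

\bibitem{YZ} J. You, Q. Zhou, Embedding of analytic quasi-periodic cocycles into analytic quasi-periodic linear systems and its applications, Comm. Math. Phys. 323 (2013), 975--1005.

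\end{thebibliography}

\end{document}
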